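\documentclass[11pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\1}{\mathbf{1}}
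\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\dr}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\bar}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Nonconvex spin glasses: a formula and a counterexample]{Nonconvex spin glasses: a variational formula, and a counterexample to the Hamilton-Jacobi conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mourrat bounded the limit free energy of the bipartite spin glass by the solution to a Hamilton-Jacobi equation, and conjectured that the bound is sharp. We disprove this conjecture, using spins that take two values. We also give an explicit variational formula for the true limit, with a polynomial rate of convergence. The formula holds for nonconvex models with arbitrary bounded vector spins. It rests on the fact that the expected log-partition function of a Gaussian field with a transitive symmetry is a concave function of the covariance.
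\end{abstract}

\maketitle

\section{Introduction}

Fix two probability measures $\pi_1$ and $\pi_2$ on $[-1,1]$, and an array $(J_{ij})$ of independent standard Gaussians. The bipartite spin glass assigns to $\si = (\si_1,\si_2) \in \R^N \times \R^N$ the energy
\begin{equation*}
H_N(\si) := N^{-\frac12} \sum_{i,j=1}^N J_{ij} \, \si_{1,i} \, \si_{2,j}.
\end{equation*}
For $t \ge 0$, we are interested in the limit as $N \to \infty$ of
\begin{equation*}
\bar F_N(t,0) := -\frac1N \E \log \int \exp\left( \sqrt{2t} H_N(\si) - N^{-1} t |\si_1|^2 |\si_2|^2 \right) \d \pi_1^{\otimes N}(\si_1) \, \d \pi_2^{\otimes N}(\si_2).
\end{equation*}
This is the value at $q = 0$ of an enriched free energy $\bar F_N(t,q)$. Here $q = (q_1,q_2)$ is a pair of \emph{paths}, that is, of bounded, right-continuous, nondecreasing maps from $[0,1)$ to $\R_+$. At $t = 0$ the spins decouple, and $\bar F_N(0,q) = \psi(\pi_1,q_1) + \psi(\pi_2,q_2)$, where $\psi$ is the one-spin Parisi functional recalled in \eqref{e.psi}. The main theorem of \cite{M} states that
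\begin{equation}
\label{e.bound}
\liminf_{N \to \infty} \bar F_N(t,0) \ge f(t,0),
\end{equation}
where $f$ is the viscosity solution to
\begin{equation}
\label{e.hj}
\dr_t f - \int_0^1 \dr_{q_1} f \, \dr_{q_2} f = 0, \qquad f(0,q) = \psi(\pi_1,q_1) + \psi(\pi_2,q_2).
\end{equation}
(Our paths are the quantile functions of the measures used in \cite{M}.) It is conjectured there that $\bar F_N(t,0)$ converges to $f(t,0)$.

Our first result replaces \eqref{e.bound} by an identity. We write $\Ent$ for the relative entropy, and for a probability measure $\nu$ and a path $q$, we set
\begin{equation}
\label{e.phi}
\varphi(\nu,q) := \sup_{\lambda} \left\{ \psi(e^\lambda \nu, q) + \int \lambda \, \d \nu \right\},
\end{equation}
the supremum being over bounded measurable functions.

\begin{theorem}
\label{t.main}
For every $t \ge 0$, the sequence $\bar F_N(t,0)$ converges to
\begin{equation}
\label{e.main}
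\inf_{\nu_1,\nu_2} \, \sup_{p_1,p_2} \, \inf_{q_1,q_2} \left\{ \sum_{a=1}^2 \left( \Ent(\nu_a | \pi_a) + \varphi(\nu_a,q_a) - \int_0^1 p_a q_a \right) + t \int_0^1 p_1 p_2 \right\},
\end{equation}
where $\nu_1,\nu_2$ range over probability measures on $[-1,1]$, and $p_1,p_2,q_1,q_2$ over paths. The error is at most $C N^{-1/6}$, for a constant $C$ that depends only on $t$.
\end{theorem}

Theorem~\ref{t.full} below extends this to the enriched free energy of models with several species of vector spins. Our second result shows that \eqref{e.main} is a strict improvement on \eqref{e.bound}, so that the conjecture is false.

\begin{theorem}
\label{t.counter}
There exist $t > 0$ and probability measures $\pi_1, \pi_2$ on $[-1,1]$, with two atoms each, such that
\begin{equation*}
\lim_{N \to \infty} \bar F_N(t,0) > f(t,0).
\end{equation*}
\end{theorem}

Let us first compare these statements with the best results known so far. For general spin distributions, the existence of the limit is due to Ho \cite{Ho}. He also obtained the rate $N^{-1/4}$ for finitely supported distributions; our exponent is worse, but our estimate is uniform over all distributions. Chen, Ho and Issa \cite{CHI} then identified the limit as $\min_\nu \{\Ent(\nu|\pi) + f^\nu(t,0)\}$, where each $f^\nu$ is the viscosity solution to an infinite-dimensional equation like \eqref{e.hj}, with initial condition $\varphi(\nu,\cdot)$. They leave open whether this minimum equals $f(t,0)$ \cite[Conjecture~1.2]{CHI}, and Theorem~\ref{t.counter} answers this question. What Theorem~\ref{t.main} adds to their representation is that all these equations can be solved: we prove that $\varphi(\nu,\cdot)$ is always convex, and that the limit at fixed $\nu$ is given by Hopf's formula \cite{Hopf}. For $\pm1$ spins, this convexity and the resulting formula were obtained by Chen, Issa and Mourrat \cite{CIM} in the centered case, and by Boursier and Mourrat \cite{BM} with an external field. The conjecture does hold for centered $\pm 1$ spins \cite{CIM} and for spherical spins \cite{CMsph}. We do not settle it for biased $\pm1$ spins.

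The convexity comes from a general property of Gaussian fields, whose simplest form is the following. Let a group act transitively on a finite set $\Sigma$, and let $Y$ be a centered Gaussian field on $\Sigma$. Then
\begin{equation*}
\E \log \sum_{\si \in \Sigma} e^{Y(\si)} \quad \text{is a concave function of the covariance of $Y$,}
\end{equation*}
as this covariance ranges over invariant kernels. Theorem~\ref{t.convex} proves this together with its analogue for the Parisi recursion. Permutations act transitively on the configurations with prescribed empirical measures. Their enriched free energy is therefore convex in $(t,q)$ already at finite $N$, and this leads to \eqref{e.main} without any appeal to viscosity solutions.

The heuristic behind Theorem~\ref{t.counter} is as follows. The limit free energy is a minimum of solutions to the equation in \eqref{e.hj}. Suppose that two of them achieve the minimum, with gradients $p$ and $p'$. Their average touches the minimum from above, so the latter can be a subsolution only if
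\begin{equation*}
\int_0^1 (p_1 - p_1')(p_2 - p_2') \le 0.
\end{equation*}
Now let the two phases have one step of replica symmetry breaking, so that $p$ and $p'$ are step functions. If the heights and the positions of the steps differ by a small amount $\delta$, then the interval between the steps contributes a positive term of order $\delta$, and the rest contributes $O(\delta^2)$. The inequality should thus fail near the endpoint of a line of first-order transitions between such phases. We realize this with sparse spins, for which the model resembles a random energy model \cite{Der}. The underlying PDE phenomenon, that minima of classical solutions may differ from the viscosity solution when the nonlinearity is not convex, is well known in finite dimensions; see for instance \cite{Roos}.

We mention some further related works. For convex models, the limit is given by the Parisi formula \cite{Gue,Tal,Panmulti,Panvec}. The bound \eqref{e.bound} was extended to vector spins in \cite{M2}, and the limit was related to critical points of a functional in \cite{CMcrit}. Other nonconvex models studied recently include spherical vector spins \cite{Chen}, the Hopfield model \cite{Hopfield} and perceptrons \cite{CMperc}. Like \cite{Ho,BM,CHI}, we use the observation of Aronow and Lopatto \cite{AL} that the disorder has a log-concave law conditionally on a sampled configuration. The reduction to a fixed empirical measure and the function $\varphi$ appear in \cite{CHI}, see also \cite{Ho,BM}, and the use of Lagrange multipliers for such constraints is as in \cite{Panvec}. Lemmas~\ref{l.phi}, \ref{l.restrict}, \ref{l.init} and Proposition~\ref{p.approx} are variants of results in these papers; we prove them in the quantitative form that we need.

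Section~\ref{s.defs} introduces the general model and states the extension of Theorem~\ref{t.main}. The convexity theorem is proved in Section~\ref{s.convex}, and the variational formula in Section~\ref{s.hopf}. Section~\ref{s.counter} contains the counterexample.

\section{Definitions and first properties}
\label{s.defs}

We fix a number of species $A \ge 1$ and a dimension $D \ge 1$, and let $\sB$ be the closed unit ball of $\R^D$. A configuration is a tuple $\si = (\si_a)_{1 \le a \le A}$ of $D$-by-$N$ matrices with columns $\si_{a,i} \in \sB$. The overlap of two configurations is
\begin{equation*}
R(\si,\tau) := \left( N^{-1} \si_a \tau_a^* \right)_{1 \le a \le A} \in \mathcal E := (\R^{D\times D})^A.
\end{equation*}
We view elements of $\mathcal E$ as block-diagonal matrices. We write $x \cdot y$ for the entrywise scalar product, $|x|$ for its norm, and $x \le y$ if $y-x$ is symmetric positive semidefinite. Let
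\begin{equation*}
\xi(x) := \sum_{n \ge 1} \mathsf C_n \cdot x^{\otimes n} \qquad (x \in \mathcal E),
\end{equation*}
where the matrices $\mathsf C_n$ are positive semidefinite and $\sum |\mathsf C_n| r^n < \infty$ for every $r$. This is the usual form of a covariance function, see \cite[Section~6]{M2}, and we let $H_N$ be a centered Gaussian field with covariance $N \xi(R(\si,\tau))$. The bipartite model is the case $A = 2$, $D = 1$, $\xi(x) = x_1x_2$. We denote by $\nabla \xi$ the gradient of the restriction of $\xi$ to symmetric matrices. Since tensor products preserve positivity,
\begin{equation}
\label{e.mono}
0 \le x \le y \quad \implies \quad 0 \le \nabla \xi(x) \le \nabla \xi(y).
\end{equation}

Let $\Q$ be the set of bounded right-continuous maps $q : [0,1) \to \mathcal E$ such that $0 \le q(s) \le q(s')$ for $s \le s'$. We set
\begin{equation*}
\la p,q \ra := \int_0^1 p \cdot q, \qquad \sH(p) := \int_0^1 \xi(p).
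\end{equation*}
Let $\Q_k$ be the cone of those $q \in \Q$ that take a constant value $q_\ell$ on $[\frac{\ell-1}{k},\frac \ell k)$ for each $\ell \in \{1,\ldots,k\}$, with the convention $q_0 = 0$. Averaging over these intervals defines a map $\Pi_k : \Q \to \Q_k$ that does not increase the $L^\infty$ norm. As $|x| \le \tr(x)$ for $x \ge 0$, we have
\begin{equation}
\label{e.proj}
|\Pi_k q - q|_{L^1} \le k^{-1} \sqrt{AD} \, |q|_{L^\infty}.
\end{equation}

It is useful to define the Parisi recursion for general kernels. Let $P$ be a nonzero finite measure on a space $\Sigma$, let $T = (T_1,\ldots,T_k)$ be bounded positive semidefinite kernels on $\Sigma$, and let $Y_1,\ldots,Y_k$ be independent measurable centered Gaussian fields with covariances $2T_1,\ldots,2T_k$. Let $\F_\ell$ be generated by the Gaussian variables from which $Y_1,\ldots,Y_\ell$ are built. We set $\cH(\si) := \sum_{\ell=1}^k (Y_\ell(\si) - T_\ell(\si,\si))$ and, for $1 \le \ell < k$,
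\begin{equation*}
X_k := \log \int e^{\cH} \, \d P, \qquad X_\ell := \frac k \ell \log \E \left[ e^{\frac \ell k X_{\ell+1}} \,\middle|\, \F_\ell \right], \qquad \Lambda(P,T) := -\E X_1.
\end{equation*}
Let $\bP$ be the joint law of the Gaussian variables and of a point $\si \in \Sigma$ whose density, with respect to the product of the Gaussian measure and $P$, is
\begin{equation}
\label{e.density}
e^{\cH(\si) - X_k} \prod_{\ell=1}^{k-1} e^{\frac \ell k (X_{\ell+1} - X_\ell)} = \exp \Big( \cH(\si) - \frac1k \sum_{\ell=1}^k X_\ell \Big).
\end{equation}
The symbols $\bE$, $\Var$ and $\Cov$ refer to $\bP$. Under $\bE_\ell$, we have in addition a copy $\si'$ of $\si$, conditionally independent of $\si$ given $\F_\ell$.

\begin{lemma}[Derivatives]
\label{l.deriv}
If $\cH$ is replaced by $\cH + \ep \phi$, with $\phi$ bounded and deterministic, then at $\ep = 0$,
\begin{equation}
\label{e.response}
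\dr_\ep X_\ell = \bE[\phi(\si) \mid \F_\ell], \qquad \dr_\ep^2 X_\ell \ge \frac \ell k \Var(\phi(\si) \mid \F_\ell).
\end{equation}
If $T^\theta = (1-\theta) T^0 + \theta T^1$, then
\begin{equation}
\label{e.interp}
\dr_\theta \Lambda(P,T^\theta) = \frac1k \sum_{\ell=1}^k \bE_\ell \Big[ \sum_{j \le \ell} (T^1_j - T^0_j)(\si,\si') \Big].
\end{equation}
\end{lemma}

\begin{proof}
For $\ell = k$, both relations in \eqref{e.response} are equalities. The other cases follow by downward induction from $\dr_\ep X_\ell = \bE[\dr_\ep X_{\ell+1} \mid \F_\ell]$ and
\begin{equation*}
\dr_\ep^2 X_\ell = \bE[\dr_\ep^2 X_{\ell+1} \mid \F_\ell] + \frac \ell k \Var(\dr_\ep X_{\ell+1} \mid \F_\ell).
\end{equation*}
For \eqref{e.interp}, take $Y_j = \sqrt{1-\theta} \, Y_j^0 + \sqrt{\theta} \, Y_j^1$ with independent fields. The same induction gives $\dr_\theta \Lambda = -\bE[\dr_\theta \cH(\si)]$. The covariance of $\dr_\theta Y_j$ with $Y_j$ is $\dot T_j := T_j^1 - T_j^0$. A Gaussian integration by parts against \eqref{e.density} thus yields
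\begin{equation*}
\bE[\dr_\theta Y_j(\si)] = \bE[\dot T_j(\si,\si)] - \frac1k \sum_{\ell \ge j} \bE_\ell[\dot T_j(\si,\si')],
\end{equation*}
and we sum over $j$.
\end{proof}

By \eqref{e.response}, $X_\ell$ is a convex function of $Y_1 + \cdots + Y_\ell$, and is $1$-Lipschitz for the supremum norm.

We return to the spin glass. Given $t \ge 0$, $q \in \Q_k$, and independent $D$-by-$N$ standard Gaussian matrices $z_{\ell,a}$, we take
\begin{equation*}
Y_\ell(\si) := \1_{\{\ell = 1\}} \sqrt{2t} \, H_N(\si) + \sum_{a=1}^A \left( (2q_{\ell,a} - 2q_{\ell-1,a})^{\frac12} z_{\ell,a} \right) \cdot \si_a,
\end{equation*}
so that $\sum_{j \le \ell} T_j = N (t \xi(R) + q_\ell \cdot R)$. For a finite measure $P$ on configurations, we set $\bar F_N^P(t,q) := N^{-1} \Lambda(P,T)$. Write $m_\ell := \bE[\si \mid \F_\ell]$, and let $\nabla$ denote the gradient in $q \in \Q_k$ for the scalar product $\la \cdot,\cdot \ra$. By \eqref{e.interp},
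\begin{equation}
\label{e.grad}
\dr_t \bar F_N^P = \frac1k \sum_{\ell=1}^k \bE_\ell [\xi(R(\si,\si'))], \qquad (\nabla \bar F_N^P)_\ell = \bE_\ell [R(\si,\si')] = \bE [R(m_\ell,m_\ell)].
\end{equation}
These derivatives are continuous on $\R_+ \times \Q_k$. Since $(m_\ell)$ is a martingale,
\begin{equation}
\label{e.cone}
\nabla \bar F_N^P \in \Q_k, \qquad |\nabla \bar F_N^P|_{L^\infty} \le \sqrt A.
\end{equation}
Replacing $k$ by a multiple only inserts trivial steps in the recursion. Hence $\bar F_N^P(t,\cdot)$ extends to a function on $\Q$ that is $\sqrt A$-Lipschitz for the $L^1$ norm. Given probability measures $\pi = (\pi_a)_{1 \le a \le A}$ on $\sB$, we write $\pi^{\otimes N} := \bigotimes_a \pi_a^{\otimes N}$, and drop the superscript $P$ when $P = \pi^{\otimes N}$. In the bipartite case, $\bar F_N$ is the enriched free energy of \cite{M}, by \cite[Propositions~2.1 and~2.2]{M}.

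For a single species and a finite measure $\rho$ on $\sB$, we define
\begin{equation}
\label{e.psi}
\psi(\rho,q) := \bar F_1^\rho(0,q),
\end{equation}
and then $\varphi$ by \eqref{e.phi}. If $t = 0$ and $P = \bigotimes_a \rho_a^{\otimes N}$, then each $X_\ell$ is a sum of independent one-spin terms. In this case $\bar F_N^P(0,q) = \sum_a \psi(\rho_a,q_a)$, and the spins are independent under $\bP$. For tuples $\nu = (\nu_a)_{1 \le a \le A}$ of probability measures on $\sB$, we define $\varphi(\nu,q)$, $\Ent(\nu|\pi)$ and the Wasserstein distance $W_1(\nu,\nu')$ by summing over species. Finally, we set
\begin{equation}
\label{e.g}
g(\nu,t,q) := \sup_{p \in \Q} \, \inf_{q' \in \Q} \left\{ \varphi(\nu,q') + \la p, q-q' \ra + t \sH(p) \right\}.
\end{equation}

\begin{theorem}
\label{t.full}
For every $M < \infty$, there exists $C = C(A,D,\xi,M) < \infty$ such that, for every $\pi$, $N \ge 1$, $t \in [0,M]$ and $q \in \Q$ with $|q|_{L^\infty} \le M$,
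\begin{equation*}
\left| \bar F_N(t,q) - \inf_\nu \left\{ \Ent(\nu|\pi) + g(\nu,t,q) \right\} \right| \le C N^{-\frac{1}{D+5}}.
\end{equation*}
Moreover, the functions $\varphi(\nu,\cdot)$ and $g(\nu,\cdot,\cdot)$ are convex for every $\nu$.
\end{theorem}

Theorem~\ref{t.main} is the bipartite case with $q = 0$. In the rest of this section and in Section~\ref{s.hopf}, we assume that $t, |q|_{L^\infty} \le M$, and constants $C$ depend only on $A, D, \xi, M$. We record two more preliminary facts.

\begin{lemma}[Properties of $\varphi$]
\label{l.phi}
Let $A = 1$. If $\nu$ has finite support and $q \in \Q_k$, then the supremum in \eqref{e.phi} is achieved, and at any maximizer the spin has law $\nu$ under $\bP$. For arbitrary $\nu,\nu'$ and $q,q' \in \Q$,
\begin{equation*}
|\varphi(\nu,q) - \varphi(\nu',q')| \le |q-q'|_{L^1} + 2 |q|_{L^1} W_1(\nu,\nu').
\end{equation*}
\end{lemma}

\begin{proof}
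The functional in \eqref{e.phi} is unchanged when a constant is added to $\lambda$, and differs from $\int \lambda \, \d \nu - \log \int e^\lambda \, \d \nu$ by at most $|q|_{L^1}$. For finitely supported $\nu$, it is thus coercive modulo constants. Its derivative in the direction $\phi$ is $\int \phi \, \d \nu - \bE[\phi(\si)]$, which proves the first claim.

The Lipschitz bound in $q$ is inherited from $\psi$, so we may take $q = q' \in \Q_k$. Let $\kappa$ be the law of a pair $(x_0,x_1)$ with marginals $\nu$ and $\nu'$. For $i \in \{0,1\}$, let $T^i$ be the kernels of the one-spin model, evaluated at the coordinate $x_i$. For a bounded function $\lambda$ of the pair, set $\Psi(\theta,\lambda) := \Lambda(e^\lambda \kappa, T^\theta) + \int \lambda \, \d \kappa$. At $\theta = 0$, replacing $e^\lambda$ by its conditional expectation given $x_0$ preserves the first term and does not decrease the second. Hence $\sup_\lambda \Psi(0,\lambda) = \varphi(\nu,q)$, and likewise $\sup_\lambda \Psi(1,\lambda) = \varphi(\nu',q)$. By \eqref{e.interp},
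\begin{equation*}
|\dr_\theta \Psi(\theta,\lambda)| \le 2 |q|_{L^1} \, \bE|x_0 - x_1|.
\end{equation*}
In particular, moving each point of $\sB$ by at most $\ep$ changes $\varphi(\nu,q)$ by at most $2 \ep |q|_{L^1}$. We may therefore assume that $\nu$ and $\nu'$ have finite support. As above, $\Psi(\theta,\cdot)$ then reaches its maximum in a fixed compact set, and at a maximizer the pair has law $\kappa$ under $\bP$. The function $\theta \mapsto \max_\lambda \Psi(\theta,\lambda)$ is Lipschitz, and wherever it is differentiable, its derivative is the value of $\dr_\theta \Psi$ at a maximizer. This is bounded by $2|q|_{L^1} \int |x_0-x_1| \, \d \kappa$, and we optimize over $\kappa$.
\end{proof}

\begin{lemma}[Cost of a constraint]
\label{l.restrict}
Let $P$ have finite support, $P(E) > 0$ and $q \in \Q_k$. With $\bP$ built from $P$, we have
\begin{equation*}
0 \le \bar F_N^{\1_E P}(t,q) - \bar F_N^P(t,q) \le -\frac kN \log \bP[\si \in E] + \frac Ck.
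\end{equation*}
\end{lemma}

\begin{proof}
Let $\Delta_\ell \le 0$ be the change in $X_\ell$ when $P$ is replaced by $\1_E P$. We have $e^{\Delta_k} = \bP[\si \in E \mid \F_k]$ and, for $\ell < k$,
\begin{equation*}
e^{\frac \ell k \Delta_\ell} = \bE \big[ e^{\frac \ell k \Delta_{\ell+1}} \mid \F_\ell \big] \ge \bE \big[ e^{\frac {\ell+1} k \Delta_{\ell+1}} \mid \F_\ell \big].
\end{equation*}
On $\F_1$, the measure $\bP$ is the original Gaussian measure, so $\bP[\si \in E] \le \E e^{\Delta_1/k}$. Since $\Delta_1$ is a $C\sqrt N$-Lipschitz function of a standard Gaussian vector, Gaussian concentration bounds the right side by $\exp(k^{-1} \E \Delta_1 + C N k^{-2})$.
\end{proof}

\section{Convexity in the covariance}
\label{s.convex}

This section is devoted to the following result.

\begin{theorem}[Convexity]
\label{t.convex}
Let a group $\Gamma$ act transitively on a finite set $\Sigma$, and let $P$ be the uniform probability measure on $\Sigma$. The map $T \mapsto \Lambda(P,T)$ is convex on the set of $k$-tuples of positive semidefinite kernels such that $T_\ell(\gamma \si, \gamma \tau) = T_\ell(\si,\tau)$ for all $\ell$, $\si$, $\tau$ and $\gamma \in \Gamma$.
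\end{theorem}

We identify $\Sigma$ with $\{1,\ldots,n\}$, give each point $i$ an extra energy $h_i$, and propagate a differential inequality along the recursion. The symmetry is only used at the very end. In this section, $\dr_i$ and $\nabla$ act on $h \in \R^n$, and $\1 = (1,\ldots,1)$. Let $\cV$ be the finite-dimensional space of differential operators
\begin{equation*}
\cD = c \, \dr_\theta + \mathsf A \cdot \nabla^2, \qquad c \in \R, \quad \mathsf A \in \R^{n \times n} \text{ symmetric}.
\end{equation*}
All differential operators below have constant coefficients.

\begin{definition}
For $\zeta \in (0,1]$, let $\cG_\zeta$ be the set of smooth positive functions $G = G(\theta,h)$ on $(0,1) \times \R^n$ with the following properties.
\begin{enumerate}
\item[(a)] $G(\theta,h+s\1) = e^{\zeta s} G(\theta,h)$ for every $s \in \R$.
\item[(b)] $\dr_i G > 0$, and $\dr_i \dr_j G \le 0$ for $i \neq j$.
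\item[(c)] For every differential operator $\cL$ in $(\theta,h)$, the ratios $\cL \dr_i G / \dr_i G$ are bounded.
\item[(d)] For every $\cD \in \cV$ and every point $(\theta,h)$, there exists $b \in \R^n$ such that
\begin{equation*}
(\cD + b \cdot \nabla)^2 G(\theta,h) \le 0.
\end{equation*}
\end{enumerate}
\end{definition}

The essential property is (d). It is modelled on the Hodge-Riemann relations of degree two for the volume of a simple polytope \cite{McM}, although we use nothing from that theory. By (a), we have $\sum_i \dr_i G = \zeta G$. Together with (c), this shows that $\cL G/G$ is bounded for every $\cL$. Thus the derivatives of $\log G$ of positive order are bounded, and all derivatives of $G$ grow at most exponentially. This justifies the differentiations under Gaussian integrals below. By (a) and (b), the matrix $\nabla^2 \log G$ has zero row sums and nonpositive off-diagonal entries, so
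\begin{equation}
\label{e.psd}
\nabla^2 \log G \ge 0.
\end{equation}

\begin{lemma}[Powers]
\label{l.power}
If $G \in \cG_\zeta$ and $r \in (0,1]$, then $G^r \in \cG_{r\zeta}$.
\end{lemma}

\begin{proof}
Property (a) is clear, and (b), (c) follow by differentiating $\dr_i G^r = r G^{r-1} \dr_i G$. On functions satisfying (a), multiplication by a constant $b_0$ coincides with $\zeta^{-1} b_0 \1 \cdot \nabla$. For such functions, (d) is thus equivalent to the existence of $b \in \R^n$ and $b_0 \in \R$ with $(\cD + b \cdot \nabla + b_0)^2 G \le 0$ at the given point. The latter condition is insensitive to multiplication of $G$ by the exponential of an affine function of $(\theta,h)$, since conjugating by such a factor only modifies $b$ and $b_0$. To transfer it from $G$ to $G^r$, we may therefore assume that $\Psi := \log G$ and its first derivatives vanish at the point.

Then $e^{r\Psi}$ agrees with $1 + r \Psi + \frac{r^2}{2} \Psi^2$ up to terms of order six, and the derivatives of $\Psi^2$ of order at most three vanish. Writing $\cL := \cD + b \cdot \nabla$ and $S := \nabla^2 \Psi$, we find at this point that
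\begin{equation*}
(\cL + b_0)^2 e^{r\Psi} = r \left[ \cL^2 \Psi + 2r \tr(\mathsf A S \mathsf A S) \right] + (b_0 + r \, \mathsf A \cdot S)^2.
\end{equation*}
By assumption, there is $b$ for which the square bracket is nonpositive at $r = 1$. The trace is nonnegative by \eqref{e.psd}, so the bracket remains nonpositive for $r \le 1$. We conclude by choosing $b_0 = -r \, \mathsf A \cdot S$.
\end{proof}

\begin{lemma}[Gaussian convolutions]
\label{l.heat}
Let $T^0, T^1$ be positive semidefinite matrices, and let $Y^\theta$ be a centered Gaussian vector with covariance $2T^\theta = 2(1-\theta) T^0 + 2\theta T^1$. If $G \in \cG_\zeta$, then $\widetilde G(\theta,h) := \E G(\theta,h+Y^\theta)$ belongs to $\cG_\zeta$.
\end{lemma}

\begin{proof}
We will express (d) as the sign of a quadratic form that solves a closed equation under the heat flow. The conclusion is then an instance of the maximum principle for tensors, in the spirit of \cite{Ham}.

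\emph{Step 1.} Let $G$ be any function satisfying (a) and (b). The matrix $\nabla^2 G$ has nonpositive off-diagonal entries and row sums $\zeta \dr_i G > 0$, so it is positive definite. Moreover, for $y \in \R^n$,
\begin{equation}
\label{e.inverse}
|(\nabla^2 G \, y)_i| \le c \, \dr_i G \ \text{ for every } i \quad \implies \quad \max_i |y_i| \le c/\zeta.
\end{equation}
Indeed, if $y_i$ is the largest coordinate of $y$, then
\begin{equation*}
(\nabla^2 G \, y)_i = \zeta y_i \, \dr_i G + \sum_{j \neq i} (y_j - y_i) \, \dr_i \dr_j G \ge \zeta y_i \, \dr_i G,
\end{equation*}
and the same argument applies to $-y$.

\emph{Step 2.} Fix $v \in \R^n$, let $W$ be a real Brownian motion, and set $G_s(\theta,h) := \E G(\theta, h + \sqrt2 W_s v)$. This function satisfies (a), (b) and (c), with bounds uniform in $s \ge 0$. It is annihilated by $\Box := \dr_s - \dr_v^2$, where $\dr_v := v \cdot \nabla$, and so are its derivatives. We show that it satisfies (d). The variable $\theta$ is fixed, and for $\cD, \cD' \in \cV$ we define the functions of $(s,h)$
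\begin{equation*}
b(\cD) := -(\nabla^2 G_s)^{-1} \nabla \cD G_s, \qquad \sM(\cD,\cD') := \cD \cD' G_s + b(\cD) \cdot \nabla \cD' G_s.
\end{equation*}
Then $\sM$ is a symmetric bilinear form on $\cV$, and
\begin{equation}
\label{e.M}
\sM(\cD,\cD) = \min_{b \in \R^n} \left\{ \cD^2 G_s + 2 b \cdot \nabla \cD G_s + b \cdot \nabla^2 G_s \, b \right\},
\end{equation}
with minimizer $b(\cD)$. Property (d) for $G_s$ says exactly that $\sM \le 0$.

Fix $\cD$, and write $b = b(\cD)$, $e := \dr_v b$ and $w := \nabla \cD \dr_v G_s + (\nabla^2 \dr_v G_s) b$. By (c) and \eqref{e.inverse}, the vector $b$ is bounded uniformly in $(s,h)$. Differentiating its definition gives $\nabla^2 G_s \, e = -w$, so $e$ is uniformly bounded for the same reason. When we differentiate \eqref{e.M} once, in $s$ or along $v$, the derivative of the minimizer does not contribute. A second differentiation along $v$ produces the extra term $2 e \cdot w$. Hence
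\begin{equation*}
\Box \, \sM(\cD,\cD) = -2 e \cdot w = -2 \sum_{i=1}^n e_i \, \sM(\cD, \dr_i \dr_v).
\end{equation*}
The crucial point is that $\dr_i \dr_v$ belongs to $\cV$. Thus $\mathcal B(s,h) \cD := -\sum_i e_i \, \dr_i \dr_v$ defines a bounded continuous family of linear maps of $\cV$, and
\begin{equation}
\label{e.closed}
\Box \, \sM(\cD,\cD) = 2 \sM(\cD, \mathcal B \cD) \qquad \text{for every } \cD \in \cV.
\end{equation}
Given $(s,h)$ and $\cD_0 \in \cV$, let $h_r := h + \sqrt2 W_r v$, and solve the linear equation $\dr_r \cD_r = \mathcal B(s-r,h_r) \cD_r$ for $r \in [0,s]$. By It\^o's formula and \eqref{e.closed}, the process $\sM(\cD_r,\cD_r)(s-r,h_r)$ is a local martingale. It is a martingale, because $\cD_r$ is bounded and $\sM$ grows at most exponentially. Its value at $r = s$ is nonpositive since $G$ satisfies (d). Therefore $\sM(\cD_0,\cD_0)(s,h) \le 0$.

\emph{Step 3.} If $T^0 = T^1$, we write this matrix as a sum of matrices $vv^*$ and apply Step~2 repeatedly. In general, (a) and (b) are clear for $\widetilde G$. By Gaussian interpolation, every differential operator $\cL$ satisfies
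\begin{equation*}
\cL \widetilde G(\theta,h) = \E \left[ (\cL' G)(\theta,h+Y^\theta) \right],
\end{equation*}
where $\cL'$ is obtained from $\cL$ by substituting $\dr_\theta + (T^1 - T^0) \cdot \nabla^2$ for $\dr_\theta$. This gives (c). The substitution maps $\cV$ to itself, so (d) at a point $(\theta_0,h)$ follows from the case of the constant covariance $2T^{\theta_0}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.convex}]
Let $T^\theta$ be a segment of invariant tuples, with fields $Y_1^\theta,\ldots,Y_k^\theta$. Set $\zeta_\ell := \ell/k$ for $\ell \ge 1$, and let $\zeta_0 \in (0,1/k]$. Define
\begin{equation*}
\Phi_k(\theta,h) := \log \sum_{i=1}^n e^{h_i}, \qquad \Phi_{\ell}(\theta,h) := \zeta_\ell^{-1} \log \E \exp \left( \zeta_\ell \Phi_{\ell+1}(\theta, h+Y_{\ell+1}^\theta) \right) \quad (0 \le \ell < k).
\end{equation*}
The function $e^{\Phi_k}$ belongs to $\cG_1$: it is annihilated by $\cD + b \cdot \nabla$ for $b_i = -\mathsf A_{ii}$. By Lemmas~\ref{l.power} and~\ref{l.heat}, we have $e^{\zeta_\ell \Phi_\ell} \in \cG_{\zeta_\ell}$ for every $\ell$. We apply (d) to $e^{\zeta_0 \Phi_0}$ at the point $(\theta,0)$, with $\cD = \dr_\theta$. As $\dr_\theta + b \cdot \nabla$ is of first order, we obtain
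\begin{equation*}
\dr_\theta^2 \Phi_0 + 2 b \cdot \dr_\theta \nabla \Phi_0 + b \cdot \nabla^2 \Phi_0 \, b \le 0.
\end{equation*}
The last term is nonnegative by \eqref{e.psd}. The function $\Phi_0(\theta,\cdot)$ is $\Gamma$-invariant, so transitivity and (a) give $\nabla \Phi_0(\theta,0) = \1/n$ for every $\theta$. The middle term therefore vanishes, and $\theta \mapsto \Phi_0(\theta,0)$ is concave. As $\zeta_0 \to 0$, this function converges to $-\Lambda(P,T^\theta) + \log n + \sum_\ell T_\ell^\theta(1,1)$, and the last sum is affine in $\theta$.
\end{proof}

\section{The constrained free energy is given by Hopf's formula}
\label{s.hopf}

Let $\Gamma$ be the group that permutes the $N$ spins of each species separately. We call \emph{class} an orbit $\Sigma$ of $\Gamma$ in the set of configurations. A class is determined by the tuple $\nu_\Sigma$ of empirical measures $N^{-1} \sum_i \delta_{\si_{a,i}}$. We write $F^\Sigma$ for the function $\bar F_N^P$, with $P$ the uniform probability measure on $\Sigma$. The kernels of the model are $\Gamma$-invariant and linear in $(t,q)$, so Theorem~\ref{t.convex} shows that
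\begin{equation}
\label{e.convex}
F^\Sigma \text{ is convex on } \R_+ \times \Q.
\end{equation}
We combine this with an approximate Hamilton-Jacobi equation, which is a discrete version of \cite[Proposition~3.1]{CHI}. The first step of its proof is the argument of \cite{AL}. The second is in the spirit of the Ghirlanda-Guerra identities \cite{GG}.

\begin{proposition}[Approximate equation]
\label{p.approx}
Let $k \ge 2$, and let $q \in \Q_k$ satisfy $q_\ell - q_{\ell-1} \ge k^{-2} \, \mathrm{Id}$ for every $\ell \in \{1,\ldots,k\}$. For every class $\Sigma$,
\begin{equation*}
\left| \dr_t F^\Sigma - \sH(\nabla F^\Sigma) \right|(t,q) \le C \left( k^{-1} + k^2 N^{-\frac12} \right).
\end{equation*}
\end{proposition}

\begin{proof}
Let $r(\si,\tau)$ be the $(d,d')$ entry of the $a$-th block of $R(\si,\tau)$, and let $V_\ell$ be the variance of $r(\si,\si')$ under $\bE_\ell$. By \eqref{e.grad} and Taylor's formula, it suffices to bound $k^{-1} \sum_\ell V_\ell$ for each $(a,d,d')$.

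\emph{Step 1.} Realize $(H_N(\si))_{\si \in \Sigma}$ as the square root of its covariance matrix applied to a standard Gaussian vector $J \in \R^\Sigma$. Then $\Gamma$ acts on $(J,z,\si)$ by permuting coordinates, and preserves $\bP$. With $(e_d)$ the canonical basis of $\R^D$, set
\begin{equation*}
w_j(\si) := N^{-1} (2q_{j,a} - 2q_{j-1,a})^{-\frac12} e_{d'} e_d^* \si_a, \qquad Z_j := w_j(\si) \cdot z_{j,a}.
\end{equation*}
We have $|w_j(\si)|^2 \le k^2/N$, and shifting $z_{j,a}$ by $\ep w_j(\si)$ adds $\ep \, r(\si,\cdot)$ to $Y_j$. In \eqref{e.density}, the term $\cH(\si)$ is affine in $(J,z)$ and each $X_\ell$ is convex. Conditionally on $\si$, the vector $(J,z)$ thus has a Lebesgue density $e^{-V}$ with $\nabla^2 V \ge \mathrm{Id}$. By the Brascamp-Lieb inequality \cite[Theorem~4.1]{BL}, the covariance matrix of such a law is at most $\mathrm{Id}$, so $\Var(Z_j \mid \si) \le k^2/N$. Since $Z_j$ is $\Gamma$-invariant and the action on $\Sigma$ is transitive, $\bE[Z_j \mid \si]$ is constant. Hence
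\begin{equation}
\label{e.varZ}
\Var(Z_j) \le k^2/N.
\end{equation}

\emph{Step 2.} Let $U_\ell$ and $K_\ell$ be the first and second derivatives in \eqref{e.response} for $\phi = r(\tau,\cdot)$, evaluated at $\tau = \si$. Then $U_\ell = r(\si,m_\ell) \in [-1,1]$ is the conditional mean of $r(\si,\si')$ given $\si$ and $\F_\ell$, so
\begin{equation}
\label{e.K}
k \, \bE K_\ell \ge \bE_\ell \left[ (r(\si,\si') - U_\ell)^2 \right] = V_\ell - \Var(U_\ell).
\end{equation}
We integrate by parts in $z_{j,a}$ in the direction $w_j(\si)$, for each fixed $\si$. Since $r(\si,\si)$ is constant on $\Sigma$, this gives
\begin{equation*}
\Cov(U_\ell,Z_j) = \1_{\{j \le \ell\}} \bE K_\ell - \frac1k \sum_{i = j}^k \Cov(U_\ell,U_i).
\end{equation*}
By \eqref{e.varZ}, the right side is at most $kN^{-1/2}$ in absolute value. This is trivially true for $j = k+1$ as well. We subtract these relations for $j = \ell, \ell+1$, and then for $j = \ell+1,\ell+2$. With $\delta := 2k^2N^{-1/2}$, we get
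\begin{equation*}
|\Var(U_\ell) - k \, \bE K_\ell| \le \delta \quad (\ell \le k), \qquad |\Cov(U_\ell,U_{\ell+1})| \le \delta \quad (\ell < k).
\end{equation*}
The first estimate and \eqref{e.K} give $V_\ell \le 2 \Var(U_\ell) + \delta$. The second gives
\begin{equation*}
\Var(U_\ell) + \Var(U_{\ell+1}) \le \bE \left[ (U_{\ell+1} - U_\ell)^2 \right] + 2\delta \le N^{-1} \bE |m_{\ell+1} - m_\ell|^2 + 2 \delta.
\end{equation*}
Martingale increments are orthogonal and $|m_k|^2 \le AN$. Therefore $\sum_\ell \Var(U_\ell) \le A + 2k\delta$, and $k^{-1} \sum_\ell V_\ell \le 2A/k + 5\delta$.
\end{proof}

For the rest of the section, we assume that $N \ge 2$ and set
\begin{equation*}
k := \lceil N^{\frac1{D+5}} \rceil, \qquad \mathcal N := (N+1)^{A(3k)^D},
\end{equation*}
so that
\begin{equation}
\label{e.scales}
k^2 N^{-\frac12} + k N^{-1} \log \mathcal N \le C/k.
\end{equation}
We say that a class is \emph{simple} if each of its empirical measures has at most $(3k)^D$ atoms. For a simple class and any tuple $\rho$ of probability measures, the method of types \cite[Lemma~2.1.9]{DZ} gives
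\begin{equation}
\label{e.types}
\mathcal N^{-1} e^{-N \Ent(\nu_\Sigma|\rho)} \le \rho^{\otimes N}(\Sigma) \le e^{-N \Ent(\nu_\Sigma|\rho)}.
\end{equation}
We also fix a set $S_k \subset \sB$ with at most $(3k)^D$ points, and a measurable map $\mathsf r : \sB \to S_k$ with $|\mathsf r(x) - x| \le 1/k$. Applying $\mathsf r$ to independent samples shows that every $\nu$ is a $W_1$-limit of tuples $\nu_{\Sigma_N}$ with $\Sigma_N$ simple.

\begin{lemma}[Initial condition]
\label{l.init}
For every simple class, $|F^\Sigma(0,q) - \varphi(\nu_\Sigma,q)| \le C/k$.
\end{lemma}

\begin{proof}
By \eqref{e.proj}, we may assume that $q \in \Q_k$. Write $\nu = \nu_\Sigma$, let $\lambda_a$ be a maximizer for $\varphi(\nu_a,q_a)$, and set $P := \bigotimes_a (e^{\lambda_a} \nu_a)^{\otimes N}$ and $c := \sum_a \int \lambda_a \, \d \nu_a$. Then
\begin{equation*}
\bar F_N^P(0,q) = \varphi(\nu,q) - c, \qquad \bar F_N^{\1_\Sigma P}(0,q) = F^\Sigma(0,q) - c - N^{-1} \log \nu^{\otimes N}(\Sigma).
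\end{equation*}
By Lemma~\ref{l.phi}, the law of $\si$ under $\bP$ is $\nu^{\otimes N}$. Hence $\bP[\si \in \Sigma] = \nu^{\otimes N}(\Sigma) \ge \mathcal N^{-1}$, and we conclude with Lemma~\ref{l.restrict} and \eqref{e.scales}.
\end{proof}

\begin{proposition}[Hopf formula]
\label{p.hopf}
For every simple class,
\begin{equation*}
|F^\Sigma(t,q) - g(\nu_\Sigma,t,q)| \le C/k.
\end{equation*}
Moreover, $|g(\nu,t,q) - g(\nu',t,q)| \le C \, W_1(\nu,\nu')$ for all $\nu,\nu'$.
\end{proposition}

\begin{proof}
Consider numbers $B, B'$ such that
\begin{equation}
\label{e.BB}
B \ge \sqrt A, \qquad B' \ge M + \sqrt{AD} + M \sup_{|x| \le B} |\nabla \xi(x)|.
\end{equation}
Define $g_{B,B'}$ as in \eqref{e.g}, with the restrictions $|p|_{L^\infty} \le B$ and $|q'|_{L^\infty} \le B'$. By Lemma~\ref{l.phi}, this function is $2B'$-Lipschitz in $\nu$. We first compare $F := F^\Sigma$ with $g_{B,B'}$, allowing $C$ to depend on $B$ and $B'$. Define $\widetilde q \in \Q_k$ by $\widetilde q_\ell := (\Pi_k q)_\ell + \ell k^{-2} \, \mathrm{Id}$. Then $|\widetilde q - q|_{L^1} \le C/k$, and Proposition~\ref{p.approx} applies throughout $\widetilde q + \Q_k$, with an error at most $C/k$.

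\emph{Step 1.} Let $p := \nabla F(t,\widetilde q)$. By \eqref{e.cone}, it is a competitor in $g_{B,B'}$. For every $q' \in \Q$ bounded by $B'$, the convexity \eqref{e.convex}, Proposition~\ref{p.approx} and Lemma~\ref{l.init} give
\begin{align*}
F(t,\widetilde q) & \le F(0,\Pi_k q') + \la p, \widetilde q - \Pi_k q' \ra + t \, \dr_t F(t,\widetilde q) \\
& \le \varphi(\nu_\Sigma,q') + \la p, q-q' \ra + t \sH(p) + C/k.
\end{align*}
Thus $F(t,q) \le g_{B,B'}(\nu_\Sigma,t,q) + C/k$.

\emph{Step 2.} For the converse bound, fix $p \in \Q$ bounded by $B$. By \eqref{e.proj}, we may assume that $p \in \Q_k$, at a cost of $C/k$. For $s \in [0,t]$ and $y \in \Q_k$, define the path
\begin{equation*}
b(s,y) := \int_0^1 \nabla \xi \big( r \nabla F(s,y) + (1-r) p \big) \, \d r.
\end{equation*}
It satisfies $\la \nabla F - p, b \ra = \sH(\nabla F) - \sH(p)$. The field $b$ is continuous and bounded, and takes values in $\Q_k$ by \eqref{e.mono} and \eqref{e.cone}. The Euler polygons for $y'(s) = b(t-s,y(s))$, $y(0) = \widetilde q$, therefore stay in $\widetilde q + \Q_k$, and a subsequence converges to a solution. By \eqref{e.BB}, this solution is bounded by $B'$ on $[0,t]$. Along it,
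\begin{equation*}
\frac{\d}{\d s} \big( F(t-s,y(s)) - \la p, y(s) \ra \big) = -\dr_t F + \sH(\nabla F) - \sH(p) \le -\sH(p) + C/k.
\end{equation*}
Integrating and using Lemma~\ref{l.init}, we obtain with $q' = y(t)$ that
\begin{equation*}
F(t,q) \ge \varphi(\nu_\Sigma,q') + \la p, q-q' \ra + t \sH(p) - C/k.
\end{equation*}
Thus $F(t,q) \ge g_{B,B'}(\nu_\Sigma,t,q) - C/k$.

\emph{Step 3.} Given $\nu$, choose simple classes with $\nu_{\Sigma_N} \to \nu$. The previous steps show that $g_{B,B'}(\nu,t,q) = \lim_N F^{\Sigma_N}(t,q)$, so this number is the same for all $(B,B')$ satisfying \eqref{e.BB}. The infimum over $|q'|_{L^\infty} \le B'$ is a continuous function of $p$ on the $L^1$-compact set $\{p \in \Q : |p|_{L^\infty} \le B\}$, and it decreases with $B'$. The limit $B' \to \infty$ therefore commutes with the supremum over $p$. Letting then $B \to \infty$, we find that $g_{B,B'} = g$. The proposition follows by taking equalities in \eqref{e.BB}.
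\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.full}]
By Lemmas~\ref{l.phi} and~\ref{l.init} and Proposition~\ref{p.hopf}, the functions $\varphi(\nu,\cdot)$ and $g(\nu,\cdot,\cdot)$ are pointwise limits of $F^{\Sigma_N}(0,\cdot)$ and $F^{\Sigma_N}$. They are thus convex. In the estimate, we may assume that $N \ge 2$, since both terms are bounded by $C$. We omit $(t,q)$ from the notation, and denote image measures under $\mathsf r$ by a hat.

Applying $\mathsf r$ to every spin changes the overlaps by at most $C/k$. By \eqref{e.interp}, replacing $\pi$ by $\widehat \pi$ thus changes $\bar F_N$ by at most $C/k$. The support of $\widehat \pi^{\otimes N}$ consists of at most $\mathcal N$ classes, all of them simple, and one of them has $\bP$-probability at least $\mathcal N^{-1}$. We use Lemma~\ref{l.restrict} at the path $\Pi_k q$, and then \eqref{e.scales}, \eqref{e.types} and Proposition~\ref{p.hopf}, to get
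\begin{equation*}
\Big| \bar F_N - \min_\Sigma \left\{ \Ent(\nu_\Sigma|\widehat \pi) + g(\nu_\Sigma) \right\} \Big| \le C/k,
\end{equation*}
where the minimum is over these classes. It remains to compare it with the infimum in the statement.

Given $\Sigma$, let $\nu_a$ have density $(\d \nu_{\Sigma,a}/\d \widehat \pi_a) \circ \mathsf r$ with respect to $\pi_a$. Then $\Ent(\nu|\pi) = \Ent(\nu_\Sigma|\widehat \pi)$ and $W_1(\nu,\nu_\Sigma) \le A/k$. Conversely, given $\nu$ with finite entropy, let $\Sigma$ be the class of a sample from $\widehat \nu^{\otimes N}$. The expected chi-square divergence of $\nu_{\Sigma,a}$ from $\widehat \nu_a$ is at most $(3k)^D/N \le Ck^{-2}$. This divergence dominates both the relative entropy and the squared total variation distance. Hence $\E W_1(\nu_\Sigma,\nu) \le C/k$ and
\begin{equation*}
\E \Ent(\nu_\Sigma|\widehat \pi) = \Ent(\widehat \nu|\widehat \pi) + \E \Ent(\nu_\Sigma|\widehat \nu) \le \Ent(\nu|\pi) + C/k.
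\end{equation*}
Since $g$ is Lipschitz in $\nu$, the minimum and the infimum differ by at most $C/k$.
\end{proof}

\section{The free energy need not be the viscosity solution}
\label{s.counter}

We now prove Theorem~\ref{t.counter}. From here on $A = 2$, $D = 1$ and $\sH(p) = \int_0^1 p_1 p_2$, and a single subscript on a path denotes the species.

We use the following facts from \cite{M}. By definition, $f(t,0) = \lim_{k \to \infty} f^{(k)}(t,0)$, where $f^{(k)}$ is the Lipschitz viscosity solution to $\dr_t f^{(k)} = \sH(\nabla f^{(k)})$ on $\R_+ \times \Q_k$, with Neumann boundary condition and the initial condition of \eqref{e.hj} \cite[Propositions~3.4 and~3.7]{M}. A continuous function $w$ is a supersolution \cite[Definition~3.1]{M} if, whenever $\phi$ is smooth and $w - \phi$ has a local minimum at $(t,x) \in (0,\infty) \times \Q_k$, one of the following holds at this point:
\begin{itemize}
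\item $\dr_t \phi \ge \sH(\nabla \phi)$;
\item $x \in \dr \Q_k$, and $\la n, \nabla \phi \ra \ge 0$ for some nonzero outer normal $n$ to $\Q_k$ at $x$.
\end{itemize}
By the comparison principle \cite[Proposition~3.2]{M}, if such a $w$ is uniformly Lipschitz in $x$ and $f^{(k)}(s,\cdot) \le w(0,\cdot)$, then $f^{(k)}(s+t,\cdot) \le w(t,\cdot)$ for every $t \ge 0$.

\subsection{Supersolutions}

Hopf's formula is known to give viscosity solutions in the whole space \cite{BE}. We need one half of this statement on the cone. The boundary is handled as in Step~5 of the proof of \cite[Theorem~4.1]{M}.

\begin{lemma}
\label{l.super}
Let $\cK$ be a compact convex subset of a Euclidean space, let $\mathsf p : \cK \to \Q_k$ be affine, and let $c : \cK \to \R$ be continuous and concave. Set
\begin{equation*}
w(t,x) := \max_{y \in \cK} \left\{ \la \mathsf p(y), x \ra + t \sH(\mathsf p(y)) + c(y) \right\}.
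\end{equation*}
If $f^{(k)}(s,\cdot) \le w(0,\cdot)$ on $\Q_k$, then $f^{(k)}(s+t,\cdot) \le w(t,\cdot)$ on $\Q_k$ for every $t \ge 0$.
\end{lemma}

\begin{proof}
The function $w$ is convex and Lipschitz on the whole space, and we check that it is a supersolution. Let $w - \phi$ have a local minimum at $(t,x) \in (0,\infty) \times \Q_k$. The differential of $\phi$ at this point is the sum of a subgradient of $w$ and of an element $n$ of the outer normal cone. There are thus maximizers $y_i$ and convex weights $\alpha_i$ such that, with $\bar y := \sum \alpha_i y_i$ and $p := \mathsf p(\bar y)$,
\begin{equation*}
\dr_t \phi = \sum \alpha_i \sH(\mathsf p(y_i)), \qquad \nabla \phi = p + n.
\end{equation*}
By concavity of $c$,
\begin{equation*}
\la p,x \ra + t \sH(p) + c(\bar y) \le w(t,x) = \la p,x \ra + t \, \dr_t \phi + \sum \alpha_i c(y_i) \le \la p,x \ra + t \, \dr_t \phi + c(\bar y),
\end{equation*}
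so $\dr_t \phi \ge \sH(p)$.

The cone $\Q_k$ is defined by the $2k$ inequalities $x_{\ell,a} - x_{\ell-1,a} \ge 0$. We write them as $\la d_j, x \ra \ge 0$, and note that $\la d_i, d_j \ra \le 0$ for $i \neq j$. Let $I$ be the set, possibly empty, of constraints that are saturated at $x$. Then $n = -\sum_{j \in I} \mu_j d_j$ with $\mu_j \ge 0$. If $\la d_j, \nabla \phi \ra \le 0$ for some $j \in I$, then the boundary alternative holds with the normal $-d_j$. Otherwise $\nabla \phi \in \Q_k$, because for $i \notin I$ we have $\la d_i, \nabla \phi \ra \ge \la d_i, p \ra \ge 0$. The gradient $\nabla \sH$ exchanges the two species, so it preserves $\Q_k$. As $\sH$ is quadratic,
\begin{equation*}
\sH(\nabla \phi) - \sH(p) = \left\langle n, \nabla \sH \left( \tfrac12 (p + \nabla \phi) \right) \right\rangle \le 0,
\end{equation*}
and therefore $\dr_t \phi \ge \sH(\nabla \phi)$.
\end{proof}

\subsection{A two-dimensional minimization problem}

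Given $\gamma \in (0,1)$ and $U \in (0,\infty)^2$, we define for $u \in \R_+^2$
\begin{equation*}
\I(u) := \sum_{a=1}^2 \left( u_a \log \frac{u_a}{U_a} - u_a + U_a \right), \qquad \chi(u) := u_1 u_2 - u_1 - \gamma u_2,
\end{equation*}
and set $\I_* := \min \{ \I(u) : u \in \R_+^2, \ \chi(u) \le 0 \}$. In our example, $\I_*$ will bound the rescaled free energy from below. The next lemma shows that a pair of points can do better than $\I_*$ under a relaxed constraint.

\begin{lemma}
\label{l.pair}
There exist $\gamma, \tau \in (0,1)$ and $U, u, u' \in (0,\infty)^2$ such that $\I(u) + \I(u') < 2 \I_*$, and such that every nonzero vertex $(y,y')$ of the box $[0,u_1] \times [0,u_2] \times [0,u_1'] \times [0,u_2']$ satisfies
\begin{equation}
\label{e.vertex}
\chi(y) + \chi(y') - \frac \tau 2 (y_1 - y_1')(y_2 - y_2') < 0.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1.} We first arrange for two nearby minimizers. Since $\chi(u) = (u_1 - \gamma)(u_2 - 1) - \gamma$, the set $\{\chi > 0\} \cap \R_+^2$ is the region above the curve
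\begin{equation*}
\mathsf u(v) := \left( \gamma(1+v), 1 + v^{-1} \right), \qquad v > 0.
\end{equation*}
Choose $U_2 := \frac32 e^{5/14}$, and set $l(v) := \log U_2 - \log(1+v^{-1})$. Then $l(2) = \frac5{14}$ and $l'(v) = \frac{1}{v(1+v)}$. We compute
\begin{equation*}
\frac{\d}{\d v} \I(\mathsf u(v)) = j_\gamma(v) - \gamma \log \frac{U_1}{\gamma}, \qquad \text{where } \ j_\gamma(v) := \gamma \log(1+v) + \frac{l(v)}{v^2},
\end{equation*}
and
\begin{equation*}
(1+v) j_\gamma'(v) = \gamma - \Theta(v), \qquad \Theta(v) := \frac{2(1+v) l(v) - 1}{v^3}, \qquad \Theta'(v) = \frac{5 - (6+4v) l(v)}{v^4}.
\end{equation*}
Thus $\Theta$ increases strictly on $(0,2]$ and decreases strictly on $[2,\infty)$, with $\Theta(2) = \frac17$. Take $\gamma$ slightly smaller than $\frac17$. There are $v_- < 2 < v_+$ such that $j_\gamma$ increases from $-\infty$ on $(0,v_-]$, decreases on $[v_-,v_+]$, and increases to $+\infty$ on $[v_+,\infty)$.

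For $c \in [j_\gamma(v_+), j_\gamma(v_-)]$, let $v < v'$ be the smallest and largest solutions of $j_\gamma = c$. The integral $\int_v^{v'} (j_\gamma - c)$ is continuous in $c$, and has opposite signs at the two ends of this range. We choose $c$ so that it vanishes, and set $U_1 := \gamma e^{c/\gamma}$. Then $\bar u := \mathsf u(v)$ and $\bar u' := \mathsf u(v')$ both minimize $\I$ on the curve. As $\gamma \uparrow \frac17$, we have $v_\pm \to 2$, hence $c \to j_{1/7}(2)$. Since $j_{1/7}$ is strictly increasing, it follows that $v, v' \to 2$.

\emph{Step 2.} We compare the Lagrange multipliers. As $\nabla \chi(\mathsf u(v)) = (v^{-1}, \gamma v)$, we have
\begin{equation*}
\nabla \I(\bar u) = -\kappa \nabla \chi(\bar u), \quad \nabla \I(\bar u') = -\kappa' \nabla \chi(\bar u'), \qquad \kappa := \frac{l(v)}{\gamma v}, \quad \kappa' := \frac{l(v')}{\gamma v'}.
\end{equation*}
At $v = 2$, the function $l(v)/v$ is positive and has derivative $\frac14 (\frac13 - \frac5{14}) < 0$. As $\gamma \uparrow \frac17$, the quantities $\kappa$, $\kappa'$ and $(\kappa - \kappa')/(v'-v)$ thus have finite positive limits. Set
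\begin{equation*}
\alpha := \frac{\bar u_1 \bar u_2}{4}, \qquad \delta := -(\bar u_1 - \bar u_1')(\bar u_2 - \bar u_2') = \frac{\gamma (v'-v)^2}{vv'} > 0.
\end{equation*}
Then $\alpha$ has a positive limit, while $\delta = O((v'-v)^2)$. We can therefore fix $\gamma$ such that $\kappa, \kappa' > 0$ and
\begin{equation}
\label{e.gain}
\kappa \alpha > \kappa'(\alpha + \delta).
\end{equation}
Since $\kappa > 0$, we have $U_a > \bar u_a$ for both $a$, so $U$ lies above the curve. The segment joining $U$ to any point of $\{\chi \le 0\} \cap \R_+^2$ meets the curve, and $\I$ is convex with its minimum at $U$. Hence $\I(\bar u) = \I(\bar u') = \I_*$.

\emph{Step 3.} For small $\tau > 0$, let
\begin{equation*}
u := \bar u + (\tau \alpha v, 0), \qquad u' := \bar u' - (\tau (\alpha + \delta) v', 0),
\end{equation*}
so that $\chi(u) = \tau \alpha$ and $\chi(u') = -\tau(\alpha+\delta)$. By \eqref{e.gain},
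\begin{equation*}
\I(u) + \I(u') = 2 \I_* - \tau \left( \kappa \alpha - \kappa'(\alpha+\delta) \right) + O(\tau^2) < 2 \I_*.
\end{equation*}
The left side of \eqref{e.vertex} equals $-\tau\delta/2 + O(\tau^2)$ at $(u,u')$ and $-\tau \alpha + O(\tau^2)$ at $(u,0)$, and it is negative at $(0,u')$. At any other nonzero vertex, one of $y,y'$ has exactly one nonzero coordinate. Its image under $\chi$ is then negative and bounded away from zero, while the other two terms are at most $O(\tau)$. So \eqref{e.vertex} holds when $\tau$ is small.
\end{proof}

\subsection{The example}

We fix $\gamma, \tau, U, u, u'$ as in Lemma~\ref{l.pair}. For small $\ep > 0$, we set
\begin{equation*}
L := \log \frac1\ep, \qquad t := \frac L \ep, \qquad b_1 := \sqrt{(1-\gamma)\ep}, \qquad b_2 := 0,
\end{equation*}
and
\begin{equation*}
\pi_a := (1 - \ep U_a) \, \delta_{-b_a} + \ep U_a \, \delta_{1-b_a} \qquad (a \in \{1,2\}).
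\end{equation*}
In view of Lemma~\ref{l.pair}, the next two propositions show that these choices satisfy the conclusion of Theorem~\ref{t.counter} for every sufficiently small $\ep$.

\begin{proposition}[Lower bound on the free energy]
We have
\begin{equation*}
\liminf_{\ep \to 0} \ \ep^{-1} \lim_{N \to \infty} \bar F_N(t,0) \ge \I_*.
\end{equation*}
\end{proposition}

\begin{proof}
Let $\Sigma$ be a class, $\si \in \Sigma$, and $\zeta \in (0,1]$. We apply the inequality $\E \log Z \le \zeta^{-1} \log \E Z^\zeta$ to the partition function, and use the subadditivity of $x \mapsto x^\zeta$, to get
\begin{equation*}
F^\Sigma(t,0) \ge (1-\zeta) \left( t \, \xi(R(\si,\si)) - \frac{\log |\Sigma|}{\zeta N} \right).
\end{equation*}
Every $\nu$ with $\Ent(\nu|\pi) < \infty$ has the form $\nu_a = (1-\ep y_a) \delta_{-b_a} + \ep y_a \delta_{1-b_a}$, for some $y \in [0,\ep^{-1}]^2$. Let $\mathsf s(r) := -r \log r - (1-r) \log(1-r)$. Approximating $\nu$ by classes with the same atoms and using Proposition~\ref{p.hopf}, we obtain
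\begin{equation}
\label{e.frac}
g(\nu,t,0) \ge (1-\zeta) \left( \ep L \big( 1 - \gamma + (1-2b_1) y_1 \big) y_2 - \frac{\mathsf s(\ep y_1) + \mathsf s(\ep y_2)}{\zeta} \right).
\end{equation}
In particular, $g(\nu,t,0) \ge 0$. The inequality $r \log(r/r') \ge r - r'$, applied to the masses at $-b_a$, also gives $\Ent(\nu|\pi) \ge \ep \I(y)$.

Suppose that the proposition fails. By Theorem~\ref{t.full}, there exist $c < \I_*$, a sequence $\ep \to 0$ and parameters $y^\ep$ such that $\Ent(\nu|\pi) + g(\nu,t,0) \le c \ep$. Then $\I(y^\ep) \le c$. Along a subsequence, $y^\ep$ thus converges to some $y$ with $\I(y) < \I_*$, which forces $\chi(y) > 0$. After division by $\ep L$, the right side of \eqref{e.frac} converges to
\begin{equation*}
(1-\zeta) \left( \chi(y) - (\zeta^{-1} - 1)(y_1+y_2) \right).
\end{equation*}
This is positive for a fixed $\zeta < 1$ close to $1$. Since $L \to \infty$, this contradicts $g(\nu,t,0) \le c\ep$.
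\end{proof}

\begin{proposition}[Upper bound on the viscosity solution]
We have
\begin{equation*}
\limsup_{\ep \to 0} \ \ep^{-1} f(t,0) \le \frac{\I(u) + \I(u')}{2}.
\end{equation*}
\end{proposition}

\begin{proof}
We bound the initial condition in two ways, using $u$ and $u'$. We evolve the two bounds separately up to time $(1-\tau)t$, and then evolve their average. Fix a small $\eta > 0$, and set $h := (1-\eta) L$ and $\beta := (1-\gamma, \sqrt \ep)$. All estimates below are uniform in $k$.

\emph{Step 1.} We show that for $\ep$ sufficiently small and every $x \in \Q_k$,
\begin{equation}
\label{e.major}
\ep^{-1} f^{(k)}(0,x) \le \I(u) + \eta + \sum_{a=1}^2 \int_0^1 \big( \beta_a x_a + u_a (x_a - h)_+ \big).
\end{equation}
The same proof applies with $u'$ in place of $u$. Fix $a$, write $\rho := \ep u_a$ and $\omega := \si + b_a \in \{0,1\}$, and let
\begin{equation*}
\Psi(x_a) := \max_{\lambda \in \R} \left\{ \psi(e^{\lambda \omega} \pi_a, x_a) + \lambda \rho \right\} \ge \psi(\pi_a,x_a).
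\end{equation*}
As in Lemma~\ref{l.phi}, the maximum is achieved, and $\bE \omega = \rho$ at a maximizer. There, by Jensen's inequality, the gradient in \eqref{e.grad} satisfies
\begin{equation*}
(\rho - b_a)^2 \le \bE[m_\ell^2] \le \bE[\si^2] \le (\rho - b_a)^2 + \rho.
\end{equation*}
We differentiate $\Psi$ along the segment from the constant path $h$ to $x_a$, as at the end of the proof of Lemma~\ref{l.phi}. This yields
\begin{equation*}
\Psi(x_a) \le \Psi(h) - (\rho-b_a)^2 h + \int_0^1 \big( (\rho-b_a)^2 x_a + \rho (x_a - h)_+ \big).
\end{equation*}
For small $\ep$, we have $(\rho-b_a)^2 \le \ep \beta_a$, so it remains to estimate the first two terms on the right side. Let $z$ be a standard Gaussian and $Z := e^{\sqrt{2h} z - h}$. Using $\si^2 = b_a^2 + (1-2b_a) \omega$ and shifting $\lambda$ by $2hb_a$, we find
\begin{equation}
\label{e.rs}
\Psi(h) - (\rho-b_a)^2 h = -\rho^2 h + \ep \max_{\lambda \in \R} \left\{ \lambda u_a - \ep^{-1} \E \log \left( 1 - \ep U_a + \ep U_a e^\lambda Z \right) \right\}.
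\end{equation}
By a Gaussian change of measure, for every $c > 0$,
\begin{equation*}
\ep^{-1} \E \log(1 + \ep c Z) = c \, \E \left[ \frac{\log(1 + c Z')}{c Z'} \right], \qquad Z' := \ep e^{\sqrt{2h} z + h} = e^{\sqrt{2h} z - \eta L}.
\end{equation*}
As $\ep \to 0$, the variable $Z'$ tends to zero almost surely. The last expectation thus tends to $1$, locally uniformly in $c$. It follows that the concave function of $\lambda$ in \eqref{e.rs} converges pointwise to $\lambda u_a + U_a - U_a e^\lambda$. This limit tends to $-\infty$ as $|\lambda| \to \infty$, so the maxima converge as well, to $u_a \log(u_a/U_a) - u_a + U_a$. Summing over $a$ proves \eqref{e.major}.

\emph{Step 2.} Let $\cK_u := \{y \in \Q_k : y_1 \le u_1, \ y_2 \le u_2\}$ and $\mathsf p(y) := \ep(\beta + y)$. For $x \in \Q_k$, the path $(u_a \1_{\{x_a > h\}})_a$ belongs to $\cK_u$. Hence \eqref{e.major} implies
\begin{equation*}
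f^{(k)}(0,x) \le \max_{y \in \cK_u} \left\{ \la \mathsf p(y), x \ra + \ep (\I(u) + \eta) - \ep h \int_0^1 (y_1+y_2) \right\}.
\end{equation*}
We have
\begin{equation*}
t \sH(\mathsf p(y)) = \ep L \int_0^1 \big( y_1 y_2 + \mathsf a(y) \big), \qquad \mathsf a(y) := (1-\gamma) y_2 + \sqrt \ep \, (1 - \gamma + y_1).
\end{equation*}
On $[0,u_1] \times [0,u_2]$, the product $y_1y_2$ is bounded by the concave function $\mathsf m_u(y) := \min(u_2y_1, u_1y_2)$, with equality at the vertices. Lemma~\ref{l.super} therefore gives
\begin{equation*}
f^{(k)}((1-\tau)t,x) \le \max_{y \in \cK_u} \left\{ \la \mathsf p(y), x \ra + c_u(y) \right\},
\end{equation*}
where $c_u$ is the concave function
\begin{equation*}
c_u(y) := \ep (\I(u) + \eta) + \ep L \int_0^1 \Big( (1-\tau) \big( \mathsf m_u(y) + \mathsf a(y) \big) - (1-\eta)(y_1+y_2) \Big).
\end{equation*}
We average this bound and the corresponding one for $u'$. The result has the form required in Lemma~\ref{l.super}, with the set $\cK_u \times \cK_{u'}$, the concave function $\frac12(c_u(y) + c_{u'}(y'))$, and the affine map $\mathsf p(\bar y)$, where $\bar y := \frac12(y+y')$. Applying the lemma for a time $\tau t$ and taking $x = 0$, we obtain
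\begin{equation}
\label{e.final}
\ep^{-1} f^{(k)}(t,0) \le \frac{\I(u) + \I(u')}{2} + \eta + O(L \sqrt \ep) + L \max W_\eta.
\end{equation}
Here the maximum is over the box in Lemma~\ref{l.pair}, and
\begin{equation*}
W_\eta(y,y') := \frac{1-\tau}{2} \big( \mathsf m_u(y) + \mathsf m_{u'}(y') \big) + \tau \, \bar y_1 \bar y_2 - \bar y_1 - \gamma \bar y_2 + \eta (\bar y_1 + \bar y_2).
\end{equation*}

\emph{Step 3.} We show that $W_\eta \le 0$ on the box when $\eta$ is small. Since
\begin{equation*}
\bar y_1 \bar y_2 = \tfrac12 (y_1y_2 + y_1'y_2') - \tfrac14 (y_1-y_1')(y_2-y_2'),
\end{equation*}
the value of $2W_0$ at a vertex is the left side of \eqref{e.vertex}. Moreover $W_\eta(0,0) = 0$. For small $\eta$, the function $W_\eta$ is thus nonpositive at all vertices.

For a general point $(y,y')$ of the box, let $V$ be uniform on $[0,1]$, and consider the random vertex given by $Y_a := u_a \1_{\{u_a V < y_a\}}$ and $Y_a' := u_a' \1_{\{u_a' V < y_a'\}}$. Its mean is $(y,y')$, and we have $\E \, \mathsf m_u(Y) = \mathsf m_u(y)$ and $\E \, \mathsf m_{u'}(Y') = \mathsf m_{u'}(y')$. The variables $\bar Y_1$ and $\bar Y_2$ are both nonincreasing functions of $V$, so $\E[\bar Y_1 \bar Y_2] \ge \bar y_1 \bar y_2$. Therefore $W_\eta(y,y') \le \E W_\eta(Y,Y') \le 0$.

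The last term in \eqref{e.final} can thus be dropped. We conclude by letting $k \to \infty$, then $\ep \to 0$, and finally $\eta \to 0$.
\end{proof}

\end{document}
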